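\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\mld}{\mathrm{mld}}
\newcommand{\mldmj}{\mathrm{mld_{MJ}}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\val}{val}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Finite determination independent of the dimension]{Finite determination of minimal log discrepancies\\ independent of the dimension\\ and its applications}
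\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study singularities of arbitrary dimension which have a log canonical section of a fixed dimension $\ell$.
We prove that their Mather-Jacobian minimal log discrepancies are computed by jet schemes whose order is bounded in terms of $\ell$ alone.
The base field may have characteristic $0$ or any characteristic above a bound which also depends only on $\ell$.
The same holds for multi-ideals on non-singular varieties with exponents in a DCC set, and it gives an ascending chain condition valid in all dimensions at once.
When the section is the whole space, we obtain Ishii's Finite Determination Conjecture, and the Musta\c{t}\u{a}-Nakamura and ACC conjectures on non-singular varieties, in every dimension, in characteristic $0$ and in large characteristic.
\end{abstract}

\section{Introduction}
\noindent
Jet schemes describe discrepancies without a resolution of singularities, and so they can be used in any characteristic.
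Let $x$ be a closed point of a $d$-dimensional variety $X$, and let $X_m(x)$ be the scheme of $m$-jets at $x$.
By \cite{dd}, \cite{is} and \cite{ir}, the Mather-Jacobian (MJ) minimal log discrepancy is
$$\mldmj(x;X)=\inf_{m\geq 0}s_m(X,x),\qquad s_m(X,x)=(m+1)d-\dim X_m(x).$$
This formula involves infinitely many $m$.
We say that $s_m(X,x)$ \emph{computes} $\mldmj(x;X)$ if it is equal to $\mldmj(x;X)$, or if it is negative (in which case $\mldmj(x;X)=-\infty$).
Ishii \cite{ish} proposed the following.

\begin{conj}[$C_d$]
There is $N_d$ such that, for every $d$-dimensional singularity $(X,x)$, some $s_m(X,x)$ with $m\leq N_d$ computes $\mldmj(x;X)$.
\end{conj}

She proved it for curves, for surfaces in characteristic $\neq 2$ and for non-degenerate hypersurfaces.
She also showed that it implies lower semi-continuity of $\mldmj$, as well as openness and stability under deformations of MJ-(log) canonical singularities.

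The corresponding statement for ideals with real exponents is the boundedness conjecture of Musta\c{t}\u{a} and Nakamura \cite{mn}, who proved it for surfaces and for monomial ideals.
In characteristic $0$, Kawakita \cite{ka1} showed that it is equivalent to Shokurov's ACC conjecture on the fixed germ, and he proved both on threefolds \cite{ka2}, \cite{ka3}.
For positive characteristic, see \cite{is2} and \cite{shi}.
The ACC conjecture is motivated by termination of flips, which follows from its general form by \cite{sho} and Landi's recent proof of lower semi-continuity \cite{la}.

One bound in \cite{ish} does not grow with $d$: the inequality $\mldmj(x;X)\geq d-1$ can be tested on $5$-jets in every dimension.
The typical singularities in that range are compound Du Val points, which are defined by means of a section of dimension $2$.
This suggests that the order of the jets should be governed by the dimension of a good section.
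The purpose of this paper is to prove such a statement.

\begin{defn}
Let $1\leq\ell\leq d$.
A $d$-dimensional singularity $(X,x)$ is \emph{$\ell$-compound} if there are functions $g_1,\ldots,g_{d-\ell}$ vanishing at $x$ whose zero scheme $Y\subset X$ is MJ-log canonical of dimension $\ell$ at $x$, that is,
$$\dim Y_m(x)\leq (m+1)\ell\quad\mbox{for all } m.$$
\end{defn}

For example, the total space of a deformation of an $\ell$-dimensional MJ-log canonical singularity, over a non-singular base of any dimension, is $\ell$-compound.
Being $d$-compound is the same as being MJ-log canonical.

\begin{thm}\label{mj}
For every $\ell\geq1$ there is an integer $N$, depending only on $\ell$, such that the following holds in characteristic $0$ and in every characteristic $p>N$.
If $(X,x)$ is an $\ell$-compound singularity of any dimension, or an arbitrary singularity of dimension $\ell$, then some $s_m(X,x)$ with $m\leq N$ computes $\mldmj(x;X)$.
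\end{thm}

\begin{cor}
For every $d$, Conjecture $C_d$ holds in characteristic $0$ and in all characteristics which are sufficiently large with respect to $d$.
\end{cor}

Since the bound on $p$ depends only on $\ell$, the theorem also applies to varieties of unbounded dimension over a fixed field of positive characteristic.

\begin{cor}\label{open}
Let the characteristic be as in Theorem \ref{mj}, and let $\varphi:\mathcal X\to T$ be a morphism of schemes of finite type whose closed fibers are $d$-dimensional varieties, $d\geq\ell$.
The closed points $x$ such that $(\mathcal X_{\varphi(x)},x)$ is $\ell$-compound are the closed points of an open subset, and $\mldmj(x;\mathcal X_{\varphi(x)})$ is lower semi-continuous on this subset.
\end{cor}

We prove the result more generally for pairs.
A \emph{multi-ideal} with exponents in $I$ is a formal product $\fa=\fa_1^{e_1}\cdots\fa_q^{e_q}$ of non-zero ideals, with $e_j\in I$.
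A pair $(A,\fa)$ with $A$ non-singular is \emph{$\ell$-compound} at $x$ if $(H,\fa|_H)$ is log canonical at $x$ for some $\ell$-dimensional non-singular germ $x\in H\subset A$.

\begin{thm}\label{pairs}
Let $\ell\geq1$ and let $I\subset\RR_{>0}$ satisfy the descending chain condition (DCC).
There is $B=B(\ell,I)$ such that the following hold in characteristic $0$ and in every characteristic $p>B$.
Let $A$ be non-singular of any dimension $n$, let $\fa$ have exponents in $I$, and let $(A,\fa)$ be $\ell$-compound at $x$.
\begin{enumerate}
\item Some prime divisor $E$ computing $\mld(x;A,\fa)$ satisfies $k_E\leq n+B$, and is obtained by blowing up its successive centers at most $B$ times.
For $n=\ell$ this holds for every pair $(A,\fa)$ with exponents in $I$.
\item The set of the numbers $\mld(x;A,\fa)-n$, for all such pairs of all dimensions, satisfies the ascending chain condition.
\item If $\fb=\prod\fb_j^{e_j}$ and $\fb_j+\fm_x^B=\fa_j+\fm_x^B$ for all $j$, then $(A,\fb)$ is $\ell$-compound at $x$ and $\mld(x;A,\fb)=\mld(x;A,\fa)$.
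\item There is a non-singular germ $x\in H'\subset A$ of dimension at most $B$ such that
$\mld(x;A,\fa)=\mld(x;H',\fa|_{H'})+\codim(H',A)$.
\end{enumerate}
\end{thm}

The case $n=\ell$ of (1), (2) and (3) consists of the Musta\c{t}\u{a}-Nakamura conjecture, the ACC conjecture and uniform ideal-adic semi-continuity on non-singular varieties.
We do not settle Conjecture $C_d$ in the finitely many excluded characteristics, and our constants are not effective.

The proof shows that a contact locus of very high order can be replaced by one of lower order.
We fix those coordinates of the arc on which the locus imposes few conditions.
What remains is a problem in at most $\ell$ variables, given by polynomials of bounded degree over a ring $K[[t]]$.
We toroidalize the family of such problems, lower the large contact orders on the toroidal model, and return to the original equations by a degeneration.
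The use of toroidalization to study points over valuation rings is due to Denef \cite{de}.
Ultraproducts were applied to log canonical thresholds in \cite{dm}, and the semi-continuity argument for jets goes back to \cite{mu} and \cite{emy}.

Section 2 recalls the facts on contact loci and toroidalization that we use.
Section 3 treats contact loci of bounded degree over $k[[t]]$.
In Section 4 we prove finite determination for contact loci, and in Section 5 we deduce the statements above.

\section{Preliminaries on log discrepancies and contact loci}
\noindent
The base field $k$ is algebraically closed, and $\NN$ contains $0$.
As in \cite{ish}, a variety is a reduced equidimensional scheme of finite type over $k$.
For $\mm=(m_1,\ldots,m_q)\in\NN^q$ we write $|\mm|=\sum m_j$.

\begin{defn}
Let $\fa_1,\ldots,\fa_q\subset k[[x_1,\ldots,x_n]]$ be ideals and let $\ee\in\RR_{>0}^q$.
In the space of arcs through the origin, consider the closed cylinder
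$$Z(\mm)=\{\gamma\mid \ord_\gamma\fa_j\geq m_j\ \mbox{for all } j\}.$$
Let $c(\mm)$ be its codimension \emph{in the space of arcs through the origin}, and put
$$a(\mm)=n+c(\mm)-\ee\cdot\mm .$$
In particular $a(\mathbf 0)=n$.
For a linear subspace $H$, we define $Z_H$, $c_H$ and $a_H$ in the same way from the restrictions of the $\fa_j$ to $H$.
\end{defn}

We apply this to a pair $(A,\fa)$ by choosing local coordinates at $x$.
The log discrepancy of a prime divisor $E$ over $A$ is $a(E;A,\fa)=k_E+1-\sum e_j\val_E\fa_j$.
A divisor with center $x$ computes $\mld(x;A,\fa)$ if its log discrepancy equals this number or is negative.

\begin{prop}[\cite{elm}, \cite{zhu}, \cite{ir}]\label{divisor}
The following hold in any characteristic.
\begin{enumerate}
\item If $E$ has center $x$, then $n+c(\val_E\fa_1,\ldots,\val_E\fa_q)\leq k_E+1$.
\item For every $\mm$ there are a prime divisor $E$ with center $x$ and an integer $b\geq1$ such that $b(k_E+1)\leq n+c(\mm)$ and $b\val_E\fa_j\geq m_j$ for all $j$.
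\end{enumerate}
Consequently $\mld(x;A,\fa)=\inf_\mm a(\mm)$, and $(A,\fa)$ is log canonical at $x$ if and only if $a(\mm)\geq0$ for all $\mm$.
\end{prop}

The next lemma is the usual proof of inversion of adjunction \cite{emy}, with one term retained.

\begin{lem}\label{section}
Let $H=\{x_{\ell+1}=\cdots=x_n=0\}$ and let $C$ be an irreducible component of $Z(\mm)$ of codimension $c(\mm)$.
Let $\delta$ be the codimension of the closure of its image under $\gamma\mapsto(\gamma_{\ell+1},\ldots,\gamma_n)$.
Then
$$a(\mm)-n\geq a_H(\mm)-\ell+\delta.$$
\end{lem}

\begin{proof}
We work modulo a high power of $t$.
The component $C$ is stable under the substitutions $t\mapsto\lambda t$, so it contains the constant arc.
Hence the fiber of the projection $C\to\overline{\mathrm{im}\,C}$ over the constant arc is non-empty, and its dimension is at least that of the general fiber.
This fiber lies in $Z_H(\mm)$. Therefore $c_H(\mm)\leq c(\mm)-\delta$.
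\end{proof}

We also need contact loci of equations which involve $t$.
Let $\mathcal L^r$ be the arc space of $\AA^r_k$, whose $K$-points form $K[[t]]^r$.
For ideals $\fb_1,\ldots,\fb_q\subset k[[t]][y_1,\ldots,y_r]$ put
$$Z_\fb(\mm)=\{\xi\in\mathcal L^r\mid \ord_t g(\xi)\geq m_j\ \mbox{for all } j \mbox{ and all } g\in\fb_j\}.$$
Let $c_\fb(\mm)$ be its codimension in $\mathcal L^r$; it is $\infty$ if the locus is empty.
Codimensions are calculated by the following case of the change of variables formula.

\begin{prop}[\cite{lo}, \cite{se}]\label{change}
Let $\mathcal Y$ be a smooth affine $k[[t]]$-scheme of relative dimension $r$.
Let $y:\mathcal Y\to\AA^r_{k[[t]]}$ be an open immersion on the generic fiber, and assume that $dy_1\wedge\cdots\wedge dy_r$ is $t^\kappa$ times a generator of $\Omega^r_{\mathcal Y/k[[t]]}$.
Then the sections of $\mathcal Y$ which meet a given connected component of the special fiber are mapped onto an irreducible cylinder of codimension $\kappa$ in $\mathcal L^r$.
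\end{prop}

Finally we recall weak toroidalization.

\begin{thm}[{\cite{ak}, \cite[Theorem 1.1]{adk}}]\label{toroidal}
Let $P\to Q$ be a dominant morphism of integral varieties in characteristic $0$, and let $F\subsetneq P$ be closed.
There are proper birational morphisms $P'\to P$ and $Q'\to Q$ from non-singular varieties, and simple normal crossing divisors $\Delta_P\subset P'$ and $\Delta_Q\subset Q'$, such that:
\begin{enumerate}
\item the induced map $f:(P',\Delta_P)\to(Q',\Delta_Q)$ is a toroidal morphism;
\item $\Delta_P$ contains the inverse image of $F$, and $P'\setminus\Delta_P\to P$ is an open immersion.
\end{enumerate}
\end{thm}

From (1) we use only that $f^{-1}(\Delta_Q)\subset\Delta_P$ and that $f^*\Omega_{Q'}(\log\Delta_Q)\to\Omega_{P'}(\log\Delta_P)$ is locally split injective.

\section{Contact loci of bounded degree over $k[[t]]$}
\noindent
In this section we prove the following proposition. Nothing is assumed about the coefficients of the equations, which are arbitrary power series in $t$.

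\begin{prop}\label{key}
Fix positive integers $r,q,D$ and a bounded DCC set $I\subset\RR_{>0}$.
There is an integer $L$ with the following property.
Let $k$ have characteristic $0$ or $p>L$, let $\fb_1,\ldots,\fb_q\subset k[[t]][y_1,\ldots,y_r]$ be generated by polynomials of degree at most $D$ in $y$, and let $\mm\in\NN^q$.
\begin{enumerate}
\item Let $\xi=(\xi_1,\ldots,\xi_r)$ be the generic point of an irreducible component of $Z_\fb(\mm)$, and write $\xi_i=\sum_l\xi_i^{(l)}t^l$.
Fix $i$, and let $h$ be the least index with $\xi_i^{(h)}\notin k$.
Then the $\xi_i^{(l)}$, $l\geq h$, are algebraically independent over $k$.
\item For every $\ee\in I^q$ and every integer $\beta\geq1$ there is $\mm'\in\NN^q$ such that
$$|\mm'|\leq L\beta,\qquad
c_\fb(\mm')-\ee\cdot\mm'\leq\max\{c_\fb(\mm)-\ee\cdot\mm,\ -\beta\}.$$
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that for every $\nu\geq1$ there is a counterexample to $L=\nu$, over a field $k_\nu$.
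We usually omit the index $\nu$ from the other data.
Fix a non-principal ultrafilter on the set of indices; ``almost all'' refers to this ultrafilter.
Either (1) fails for almost all $\nu$, or (2) does.

In the first case let $C$ be a component for which (1) fails, say with $i=1$.
In the second case $Z_\fb(\mm)\neq\emptyset$, since otherwise $\mm'=\mathbf 0$ would do, and we let $C$ be a component of codimension $c_\fb(\mm)$.
In both cases let $\xi\in\Omega_\nu[[t]]^r$ be the generic point of $C$, where $\Omega_\nu\supset k_\nu$ is algebraically closed.
Write
$$\xi_1=\alpha+t^h\psi,\qquad \alpha\in k_\nu[t],\quad \psi\in\Omega_\nu[[t]],\quad\psi(0)\notin k_\nu.$$
As $k_\nu[[t]]$ is a principal ideal domain, each $\fb_j$ is generated by $\binom{D+r}{r}$ polynomials $g_{jl}$ of degree at most $D$.

\vskip.2truecm\noindent
{\bf Step 1.} \emph{A toroidal model.}
Let $k^*$, $O$ and $O'$ be the ultraproducts of the $k_\nu$, the $k_\nu[[t]]$ and the $\Omega_\nu[[t]]$.
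Then $k^*$ is algebraically closed of characteristic $0$, and $O\subset O'$ are valuation rings containing $k^*$.
Put $\pi_0=t^h$, $\pi_j=t^{m_j}$ for $1\leq j\leq q$, and $\pi=\pi_0\pi_1\cdots\pi_q$, viewed as elements of $O$.
Let $R\subset O$ be the $k^*$-algebra generated by $\alpha$, the $\pi_j$ and the coefficients of the $g_{jl}$.
Let
$$S=R\bigl[\xi_1,\ldots,\xi_r,\ \psi,\ g_{jl}(\xi)/\pi_j\bigr]\subset O'.$$
Both are finitely generated domains over $k^*$.
A non-zero polynomial over $k_\nu[[t]]$ cannot vanish on a non-empty cylinder.
Hence $\xi_1,\ldots,\xi_r$ are algebraically independent over $R$.
Writing $y_i$ for $\xi_i$ regarded as a function on $\spec S$, we have
$$S[1/\pi]=R[1/\pi][y_1,\ldots,y_r].$$

Apply Theorem \ref{toroidal} to $\spec S\to\spec R$ and $F=\{\pi=0\}$.
By the valuative criterion of properness, the inclusions $S\subset O'$ and $R\subset O$ lift to points $\eta\in P'(O')$ and $\theta\in Q'(O)$, and $f(\eta)=\theta$.
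Choose an affine neighborhood $V$ of the center of $\theta$, and an affine neighborhood $U\subset f^{-1}(V)$ of the center of $\eta$.
After shrinking them, there are \'etale coordinates $u_1,u_2,\ldots$ on $V$ and $z_1,z_2,\ldots$ on $U$ such that the components of the boundaries are $\{u_i=0\}$, $i\leq\sigma'$, and $\{z_i=0\}$, $i\leq\sigma$, and all of them contain the respective centers.
Below, a monomial means a monomial in $z_1,\ldots,z_\sigma$.
We have the following properties.
\begin{enumerate}
\item[(a)] Each $u_i$, $i\leq\sigma'$, is a unit times a monomial $z^{b_i}$ on $U$, and $f^*\Omega_V(\log)\to\Omega_U(\log)$ is split injective.
\item[(b)] There are polynomials $G_{jl}\in\mathcal O(V)[y]$ with $G_{jl}(\theta;y)=g_{jl}(y)$. On $U$, the function $\pi_j$ is a unit times a monomial $z^{\mu_j}$, and it divides $G_{jl}$. Moreover $\psi$ is regular on $U$, and $y_1=\alpha+\pi_0\psi$.
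\item[(c)] The map $(f,y):U\setminus\Delta_P\to V\times\AA^r$ is an open immersion. The form $dy_1\wedge\cdots\wedge dy_r$ is a monomial $z^\kappa$ times a generator of $\bigwedge^r\Omega_{U/V}(\log)$.
\end{enumerate}
Here $b_i,\mu_j,\kappa\in\NN^\sigma$.
To see (c), note that the composite of $(f,y)$ with $V\times\AA^r\to\spec R\times\AA^r$ is an open immersion.
So $(f,y)$ is a birational monomorphism into a non-singular variety, hence an open immersion.
It follows that the form vanishes only along the boundary.

These data are defined over a finitely generated subring of $k^*$.
After enlarging this subring, all the stated properties hold on every fiber over its spectrum.
Its inclusion in $k^*$ is induced by homomorphisms to $k_\nu$ for almost all $\nu$.
Thus, for almost all $\nu$, we obtain $f:U\to V$ over $k_\nu$ with the same properties, together with arcs $\eta\in U(\Omega_\nu[[t]])$ and $\theta\in V(k_\nu[[t]])$ such that $f(\eta)=\theta$ and $y(\eta)=\xi$.
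\emph{The vectors $b_i$, $\mu_j$ and $\kappa$ do not depend on $\nu$.}
Put
$$w=(\ord_\eta z_1,\ldots,\ord_\eta z_\sigma)\in\ZZ_{>0}^\sigma .$$
This vector does depend on $\nu$, and $m_j=\mu_j\cdot w$.

\vskip.2truecm\noindent
{\bf Step 2.} \emph{The cylinder attached to an arc on $U$.}
Fix such a $\nu$ and an algebraically closed field $K\supset k_\nu$.

\vskip.1truecm\noindent
{\bf Claim.} Let $\eta'$ be an arc on $U$ over an extension of $K$, with $\theta'=f(\eta')\in V(K[[t]])$ and $(\ord_{\eta'}z_i)_{i\leq\sigma}=w'\in\ZZ_{>0}^\sigma$.
Then $y(\eta')$ lies in an irreducible cylinder of codimension $\kappa\cdot w'$ in $\mathcal L^r_K$, on which
$$\ord_tG_{jl}(\theta';y)\geq\mu_j\cdot w'\quad\mbox{for all } j,l.$$

For the proof, consider the $K[[t]]$-schemes
$$\mathcal U=\{z_i=t^{w'_i}\zeta_i\}\subset (U\times\GG_m^\sigma)_{K[[t]]},\qquad
\mathcal V=\{u_i=t^{b_i\cdot w'}\zeta'_i\}\subset (V\times\GG_m^{\sigma'})_{K[[t]]}.$$
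Each is \'etale over a product of a torus and an affine space, and so is smooth over $K[[t]]$.
Their sheaves of relative differentials are the pull-backs of $\Omega_U(\log)$ and $\Omega_V(\log)$.
By (a), $f$ induces a smooth morphism $\mathcal U\to\mathcal V$.
The arc $\theta'$ lifts to a section of $\mathcal V$. Let $\mathcal Y$ be the fiber of $\mathcal U$ over this section.
Then $\mathcal Y$ is smooth over $K[[t]]$, and $\eta'$ lifts to it.
By (c), the map $y:\mathcal Y\to\AA^r$ satisfies the assumptions of Proposition \ref{change} with exponent $\kappa\cdot w'$.
Take the connected component of the special fiber met by $\eta'$.
The resulting cylinder satisfies the required inequalities by (b). This proves the Claim.

Apply the Claim to $\eta$, with $K=k_\nu$.
The cylinder is irreducible, lies in $Z_\fb(\mm)$, and contains the generic point of the component $C$.
So it is dense in $C$, and
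\begin{equation}\label{codimC}
\codim C=\kappa\cdot w .
\end{equation}

\vskip.1truecm\noindent
{\bf Step 3.} \emph{Proof of} (1).
Let $\mathcal Y$ be the scheme constructed for $\eta$.
Its special fiber is a fiber of the morphism
$$\{z_1=\cdots=z_\sigma=0\}\times\GG_m^\sigma\longrightarrow\{u_1=\cdots=u_{\sigma'}=0\}\times\GG_m^{\sigma'},$$
which does not involve $w$.
Therefore these special fibers, for almost all $\nu$, come from one smooth variety over $k^*$.
Let $Y$ be its connected component containing the reduction of $\eta$.
The function $\psi$ is not constant on $Y$, because its value at this reduction is not in $k^*$.
As $k^*$ has characteristic $0$, we have $d(\psi|_Y)\neq0$.

Hence, for almost all $\nu$, the morphism $\psi:\mathcal Y\to\AA^1_{k_\nu[[t]]}$ is smooth at the general point of the corresponding component $Y_\nu$.
By Hensel's lemma, it maps the sections meeting $Y_\nu$ onto a dense subset of $\mathcal L^1$.
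The images of these sections under $y$ lie in $C$, so $(y_1-\alpha)/t^h$ maps $C$ dominantly to $\mathcal L^1$.
This is assertion (1). So (1) holds for almost all $\nu$, and we must be in the second case.

\vskip.2truecm\noindent
{\bf Step 4.} \emph{Proof of} (2).
Put $\lambda_i=\kappa_i-\sum_je_j\mu_{ji}$. By (\ref{codimC}),
$$c_\fb(\mm)-\ee\cdot\mm=\lambda\cdot w.$$
Let $\bar e_j$ and $\bar\lambda_i$ be the limits of $e_j$ and $\lambda_i$ along the ultrafilter.
By the DCC, $I$ misses an interval $(\bar e_j,\bar e_j+\epsilon)$.
So $e_j\leq\bar e_j$ and $\lambda_i\geq\bar\lambda_i$ for almost all $\nu$.

Call an index $i\leq\sigma$ \emph{large} if $w_i/\beta\to\infty$ along the ultrafilter.
If no index is large, then $|\mm|\leq\nu\beta$ for almost all $\nu$, and $\mm'=\mm$ gives a contradiction.
So there is a large index.
We define $w'\in\ZZ_{>0}^\sigma$ by keeping $w'_i=w_i$ when $i$ is not large, and by the following rule for the large indices.
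\begin{enumerate}
\item[$\bullet$] If $\bar\lambda_i\geq0$ for every large $i$, put $w'_i=1$ for all of them. Then $\lambda\cdot w'\leq\lambda\cdot w$.
\item[$\bullet$] If $\bar\lambda_{i_0}<0$ for some large $i_0$, put $w'_{i_0}=L'\beta$, and put $w'_i=1$ for the other large $i$. For a sufficiently big integer $L'$ independent of $\nu$, we have $\lambda\cdot w'\leq-\beta$.
\end{enumerate}
Let $m'_j=\mu_j\cdot w'$.
In both cases $|\mm'|/\beta$ is bounded along the ultrafilter.
Thus, for almost all $\nu$,
\begin{equation}\label{choice}
|\mm'|\leq\nu\beta,\qquad |\mm'|<w_i\ \mbox{ for all large } i,\qquad \lambda\cdot w'\leq\max\{\lambda\cdot w,-\beta\}.
\end{equation}
Fix such a $\nu$. To obtain a contradiction it remains to show that
\begin{equation}\label{goal}
c_\fb(\mm')\leq\kappa\cdot w'.
\end{equation}

Let $\tau$ be a variable.
Since the $z_i$ are \'etale coordinates, there is a unique point $\eta_\tau\in U(\Omega_\nu[\tau][[t]])$ which is congruent to $\eta$ modulo $t$ and satisfies
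$$z_i(\eta_\tau)=\tau t^{w'_i}\ \mbox{ for large } i,\qquad z_i(\eta_\tau)=z_i(\eta)\ \mbox{ for all other coordinates}.$$
Put $\theta_\tau=f(\eta_\tau)$ and $M'=|\mm'|+1$.
The conditions $\ord_tG_{jl}(\theta_\tau;y)\geq m'_j$ on $y$ modulo $t^{M'}$ define a closed subscheme $\mathcal Z\subset\AA^1_\tau\times\AA^{rM'}$ over $\Omega_\nu$.
For $\tau\in\Omega_\nu\setminus\{0\}$, the Claim with $K=\Omega_\nu$ shows that the fiber $\mathcal Z_\tau$ contains $y(\eta_\tau)$, and has codimension at most $\kappa\cdot w'$ at that point.
So $\tau\mapsto y(\eta_\tau)$ is a section of $\mathcal Z\to\AA^1$.
The local dimension of the fibers is upper semi-continuous along this section.
Hence $\codim\mathcal Z_0\leq\kappa\cdot w'$.

By (\ref{choice}), the coordinates of $\eta_0$ and $\eta$ agree modulo $t^{M'}$.
By \'etaleness $\eta_0\equiv\eta$, and so $\theta_0\equiv\theta$, modulo $t^{M'}$.
Therefore $\mathcal Z_0$ is the truncation of $Z_\fb(\mm')$, with scalars extended to $\Omega_\nu$.
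This proves (\ref{goal}).
\end{proof}

\section{Finite determination}
\noindent
In this section we prove the following statement, from which all our results follow.

\begin{thm}\label{main}
Let $\ell\geq1$ and let $I\subset\RR_{>0}$ be a DCC set.
There is $N=N(\ell,I)$ such that the following hold if $k$ has characteristic $0$ or $p>N$.
Let $n\geq\ell$, let $\fa_1,\ldots,\fa_q\subset k[[x_1,\ldots,x_n]]$ be proper ideals, let $\ee\in I^q$, and put $H=\{x_{\ell+1}=\cdots=x_n=0\}$.
\begin{enumerate}
\item If $a_H(\mm)\geq0$ for all $\mm$, then $\inf a(\mm)$ is attained at some $\mm$ with $|\mm|\leq N$.
\item If $a_H(\mm)\geq0$ whenever $|\mm|\leq N$, then $a_H(\mm)\geq0$ for all $\mm$.
\end{enumerate}
\end{thm}

We first explain how to pass to the setting of Section 3.
Fix $\mm\neq\mathbf 0$ and put $M=|\mm|$.
Adding $(x_1,\ldots,x_n)^M$ to the ideals does not change $Z(\mm')$ for $|\mm'|\leq M$, so we may take them to be generated by polynomials.
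Let $C$ be a component of $Z(\mm)$ of codimension $c(\mm)$, and let $\gamma\in(t\Omega[[t]])^n$ be its generic point, with $\Omega$ algebraically closed.

For $T\subset\{1,\ldots,\ell\}$ and $\rho\geq1$, let $P_{T,\rho}$ be the coordinate projection which sends an arc $(x_1(t),\ldots,x_n(t))$ through the origin to
$$\bigl(\,x_i(t)\ \ (i\notin T),\qquad x_i(t)\bmod t^\rho\ \ (i\in T)\,\bigr).$$
Let $\delta(T,\rho)$ be the codimension of $\overline{P_{T,\rho}(C)}$, and put $\delta(T)=\delta(T,1)$.
Clearly
\begin{equation}\label{rho}
\delta(T,\rho)\leq\delta(T)+\ell\rho .
\end{equation}
Let $K=K_{T,\rho}\subset\Omega$ be the algebraic closure of the field generated over $k$ by the coordinates of $P_{T,\rho}(\gamma)$.
For $i\in T$, choose $\alpha_i\in K[t]$ with $\alpha_i\equiv\gamma_i\bmod t^\rho$, and substitute
$$x_i=\gamma_i\ \ (i\notin T),\qquad x_i=\alpha_i+t^\rho y_i\ \ (i\in T).$$
Let $\fb_j\subset K[[t]][y_i\mid i\in T]$ be generated by $t^M$ and the images of the generators of $\fa_j$.
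Put $\xi_i=(\gamma_i-\alpha_i)/t^\rho$.

\begin{lem}\label{fiber}
For $|\mm'|\leq M$ we have
$$c(\mm')\leq\delta(T,\rho)+c_\fb(\mm'),$$
and equality holds for $\mm'=\mm$.
The point $\xi$ is the generic point, over $K$, of a component of $Z_\fb(\mm)$ of codimension $c_\fb(\mm)$.
\end{lem}

\begin{proof}
All the loci are cylinders, so we can count dimensions at a finite level.
The set $Z_\fb(\mm')$ is the fiber of $Z(\mm')$ over the geometric generic point of $\overline{P_{T,\rho}(C)}$.
A component of this fiber of codimension $c'$ gives an irreducible subset of $Z(\mm')$ of codimension $\delta(T,\rho)+c'$.
This proves the inequality.
By additivity of transcendence degrees, the closure of $\xi$ over $K$ has codimension $c(\mm)-\delta(T,\rho)$.
It lies in $Z_\fb(\mm)$, and the other assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Statement (2) involves only $H$, so in proving it we assume $n=\ell$.
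Let $e_0=\min I$.
If $\sum e_j>\ell$, then at most $\ell/e_0+1$ of the $e_j$ already have sum greater than $\ell$.
The corresponding vector $\mm$ of zeros and ones has $c_H(\mm)=0$ and $a_H(\mm)<0$.
So for both statements we may assume that $\sum e_j\leq\ell$.
Then $q\leq\ell/e_0$, and we may assume $I\subset(0,\ell]$.

\vskip.1truecm\noindent
{\bf Claim.} There is $N$ such that the following holds in characteristic $0$ or $p>N$.
Assume that $a_H\geq0$ or that $n=\ell$.
Then for every $\mm$ with $|\mm|>N$ there is $\mm'$ such that
$$|\mm'|<|\mm|,\qquad a(\mm')\leq\max\{a(\mm),\ n-\ell-1\}.$$

The Claim implies the theorem.
Indeed, if $a_H\geq0$, then $a\geq n-\ell$ by Lemma \ref{section}, so the Claim gives $a(\mm')\leq a(\mm)$.
Repeating this, we reach the finite set $\{|\mm|\leq N\}$, and (1) follows.
If $n=\ell$ and $a(\mm)<0$, then $a(\mm')<0$, and (2) follows in the same way.

Suppose that the Claim is false.
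Take a sequence of counterexamples in which $M=|\mm|\to\infty$ and each prime occurs as the characteristic only finitely often.
The dimension $n$ may vary freely.
We may assume that $q$ is constant.
We have $a(\mm)<n$, because otherwise $\mm'=\mathbf 0$ would do.
We use the notation introduced above.

\vskip.2truecm\noindent
{\bf Step 1.} \emph{Choice of the variables.}
If $n=\ell$, then $\delta(\{1,\ldots,\ell\})=0$.
If $a_H\geq0$, then Lemma \ref{section} gives
$$\delta(\{1,\ldots,\ell\})\leq a(\mm)-n+\ell-a_H(\mm)\leq\ell .$$
Pass to a subsequence such that $\delta(T)/M$ converges in $[0,\infty]$ for every $T\subset\{1,\ldots,\ell\}$.
The limit is $0$ for the whole set.
Choose a minimal $T$ for which it is $0$.

If $T=\emptyset$, then $c(\mm)=\delta(\emptyset)=o(M)$.
For $m'_j=\lfloor m_j/2\rfloor$ we then have
$$a(\mm')-n\leq c(\mm)-e_0(M-q)/2\longrightarrow-\infty,$$
a contradiction.
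So $T\neq\emptyset$.
By the minimality of $T$, there is a positive integer $D_0$ such that eventually
\begin{equation}\label{gap}
\delta(T\setminus\{i\})-\delta(T)\geq 2M/D_0\quad\mbox{for all } i\in T.
\end{equation}

\vskip.1truecm\noindent
{\bf Step 2.} \emph{There are integers $\rho=o(M)$ such that eventually}
\begin{equation}\label{digits}
\gamma_i^{(l)}\in K_{T,\rho}\quad\mbox{for all } i\in T\mbox{ and } l<2M/D_0 .
\end{equation}
First fix an integer $D$ and take $\rho=\lceil M/D\rceil$.
After the substitution, every term of degree greater than $D$ in $y$ is divisible by $t^M$.
So the $\fb_j$ are generated in degree at most $D$.
By Lemma \ref{fiber}, Proposition \ref{key} (1) applies to $\xi$ over $K_{T,\rho}$, for all late members of the sequence.

Let $i\in T$, and let $h$ be the least index with $\gamma_i^{(h)}\notin K_{T,\rho}$.
Then the $\gamma_i^{(l)}$, $l\geq h$, are algebraically independent over $K_{T,\rho}$, and hence over $K_{T,1}$.
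Adding the coordinate $x_i(t)$ to the projection $P_{T,1}$ therefore increases the codimension of the image by at most $h$, that is,
$$\delta(T\setminus\{i\})\leq\delta(T)+h.$$
By (\ref{gap}) we obtain $h\geq2M/D_0$.
Thus, for each fixed $D$, (\ref{digits}) holds eventually with $\rho=\lceil M/D\rceil$.
Letting $D$ tend to infinity sufficiently slowly, we obtain the required $\rho$.

\vskip.2truecm\noindent
{\bf Step 3.} \emph{Lowering the order.}
Take $\rho$ as in Step 2; eventually $\rho\leq M/D_0$.
By (\ref{digits}) we can choose $\alpha_i=\sum_{l<2M/D_0}\gamma_i^{(l)}t^l$.
Then $\ord_t\xi_i\geq M/D_0$ for all $i\in T$.
Put
$$\fb'_j=\fb_j+(y_i\mid i\in T)^{D_0}.$$
These ideals are generated in degree at most $D_0$, and $\xi\in Z_{\fb'}(\mm)$.
Hence $c_{\fb'}(\mm)=c_\fb(\mm)$, while $c_{\fb'}(\mm')\geq c_\fb(\mm')$ for every $\mm'$.

Put $\delta=\delta(T,\rho)$ and $\beta=\delta+\ell+1$.
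By (\ref{rho}), $\beta=o(M)$.
Apply Proposition \ref{key} (2) to $\fb'$ over $K_{T,\rho}$.
Its constant $L$ depends only on $\#T$, $q$, $D_0$ and $I$, which are fixed along the sequence.
So we eventually obtain $\mm'$ with $|\mm'|\leq L\beta<M$, and Lemma \ref{fiber} gives
\begin{align*}
a(\mm')-n&\leq\delta+c_{\fb'}(\mm')-\ee\cdot\mm'\\
&\leq\max\{\delta+c_\fb(\mm)-\ee\cdot\mm,\ \delta-\beta\}\\
&=\max\{a(\mm)-n,\ -\ell-1\}.
\end{align*}
This contradicts the choice of the sequence.
\end{proof}

\section{Applications to minimal log discrepancies}
\noindent
We begin with the Mather-Jacobian case.

\begin{proof}[Proof of Theorem \ref{mj}]
Take $N=N(2\ell,\{\ell\})\geq1$ from Theorem \ref{main}.

Let $(X,x)$ be $\ell$-compound of dimension $d$, with section $Y=\{g_1=\cdots=g_{d-\ell}=0\}$.
The embedding dimension of $Y$ at $x$ is $\dim Y_1(x)\leq2\ell$.
So we can write
$$\widehat{\mathcal O}_{X,x}=k[[x_1,\ldots,x_{d+\ell}]]/\fa_1,\qquad x_{2\ell+i}\mapsto g_i .$$
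Put $e_1=\ell$ and $H=\{x_{2\ell+1}=\cdots=x_{d+\ell}=0\}$.
For $m\geq0$, counting dimensions gives
$$a(m+1)=s_m(X,x),\qquad a_H(m+1)=(m+1)\ell-\dim Y_m(x)\geq0 .$$
Since $a(0)\geq a(1)$, the assertion follows from Theorem \ref{main} (1).

Next let $Y$ be any scheme of finite type and let $x\in Y$ be a closed point.
The same calculation and Theorem \ref{main} (2) show the following:
\begin{equation}\label{test}
\mbox{if }\dim Y_m(x)\leq(m+1)\ell\mbox{ for }m\leq N,\mbox{ then this holds for all }m.
\end{equation}
Therefore an $\ell$-dimensional singularity either has $s_m<0$ for some $m\leq N$, or is $\ell$-compound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{open}]
For any morphism and any $m$, the dimension of the scheme of $m$-jets at $x$ of the fiber through $x$ is upper semi-continuous in $x$ (see \cite[proof of Proposition 4.1]{ish}).
Suppose that the fiber of $\varphi$ is $\ell$-compound at $x$, and extend the functions $g_i$ to a neighborhood of $x$ in $\mathcal X$.
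Apply the semi-continuity to $(\varphi,g_1,\ldots,g_{d-\ell})$ for $m\leq N$.
By (\ref{test}), the fibers of $\varphi$ are $\ell$-compound at all closed points near $x$.
At these points $\mldmj=\min_{m\leq N}s_m$ by Theorem \ref{mj}, and this function is lower semi-continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
Let $N=N(\ell,I)$.
We discard the $\fa_j$ which are trivial at $x$, and choose local coordinates in which $H$ is a coordinate subspace.
For an $\ell$-compound pair we have $\sum e_j\leq\ell$, and Lemma \ref{section} gives $n-\ell\leq\mld(x;A,\fa)\leq n$.
By Theorem \ref{main} there is $\mm$ such that
\begin{equation}\label{value}
|\mm|\leq N,\qquad \mld(x;A,\fa)-n=c(\mm)-\ee\cdot\mm,\qquad 0\leq c(\mm)\leq\ell N .
\end{equation}

(1) Take $E$ and $b$ as in Proposition \ref{divisor} (2).
Then $b\cdot a(E;A,\fa)\leq a(\mm)$, so $E$ computes the minimal log discrepancy, and $k_E+1\leq n+\ell N$.
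The first blow-up contributes at least $n-1$ to $k_E$, and each later one contributes at least $1$.
So at most $\ell N+1$ blow-ups are needed.

Now let $n=\ell$ and let the pair not be log canonical.
If $\sum e_j>\ell$, the blow-up of $x$ gives a negative log discrepancy.
Otherwise Theorem \ref{main} (2) gives $\mm$ with $|\mm|\leq N$ and $a(\mm)<0$, and the same argument applies.

(2) In (\ref{value}), the integer $c(\mm)$ takes finitely many values.
The number $\ee\cdot\mm$ is a sum of at most $N$ elements of $I$, and such sums form a DCC set.

(3) If $B\geq N$, the functions $a$ and $a_H$ of $\fa$ and of $\fb$ agree for $|\mm|\leq N$.
By Theorem \ref{main} (2), the pair $(H,\fb|_H)$ is log canonical.
By Theorem \ref{main} (1), the two minimal log discrepancies are equal.

(4) Identify the arcs through the origin modulo $t^{N+1}$ with $(k^n)^N$.
For each $\mm$ with $|\mm|\leq N$, choose a linear subspace $\Lambda_\mm\subset(k^n)^N$ of dimension $\min\{c(\mm),\ell N\}$ which meets $Z(\mm)$ in a finite set.
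Let $H'\subset k^n$ be spanned by $H$ and the images of all the $\Lambda_\mm$ under the $N$ projections.
As $q\leq\ell/\min I$, the dimension $n'$ of $H'$ is bounded in terms of $\ell$ and $I$.

We have $\Lambda_\mm\subset(H')^N$, and every component of $Z_{H'}(\mm)$ contains the origin.
Hence $c_{H'}(\mm)\geq\dim\Lambda_\mm$.
Together with Lemma \ref{section}, this yields
$$\min\{a(\mm)-n,\ 0\}\leq a_{H'}(\mm)-n'\leq a(\mm)-n\qquad(|\mm|\leq N).$$
Both $(A,\fa)$ and $(H',\fa|_{H'})$ are $\ell$-compound.
Taking the minimum over $|\mm|\leq N$ gives the assertion.
\end{proof}

\begin{rem}
The assumption on the characteristic is used only in Proposition \ref{key}.
If that proposition holds in a given characteristic $p$, then so do all the results of this paper.
Our proof of it relies on toroidalization and generic smoothness, and gives no information for small $p$.
\end{rem}

\begin{rem}
An $\ell$-compound singularity of dimension $d$ satisfies $\mldmj(x;X)\geq d-\ell$.
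We do not know whether, conversely, $\mldmj(x;X)\geq d-i$ forces $(X,x)$ to be $\ell$-compound with $\ell$ bounded in terms of $i$.
\end{rem}

\end{document}
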